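\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\il}{\ensuremath{\mathbf{IL}}}
\newcommand{\extil}[1]{\ensuremath{\mathbf{IL}\mathsf{#1}}}
\newcommand{\ilal}{\ensuremath{\mathbf{IL}(\mathrm{All})}}
\newcommand{\sot}{\ensuremath{\mathsf{S}^1_2}}
\newcommand{\pa}{\ensuremath{\mathsf{PA}}}
\newcommand{\isig}[1]{\ensuremath{\mathrm{I}\Sigma_{#1}}}
\newcommand{\Ex}{\mathsf{Ex}}
\newcommand{\Rf}{\mathsf{Ref}}
\newcommand{\Con}{\mathsf{Con}}
\newcommand{\forallcut}{\forall^{\mathsf{Cut}}}
\newcommand{\existscut}{\exists^{\mathsf{Cut}}}
\newcommand{\cmp}{\mathbin{;}}
\newcommand{\All}{\mathfrak{All}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{A complete hierarchy of interpretability principles\\ for all reasonable arithmetical theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

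\begin{document}
\maketitle

\begin{abstract}
The logic \ilal{} consists of the modal laws of formalized interpretability that are provable in every reasonable arithmetical theory. So far only lower and upper bounds for it were known. In this paper we determine \ilal. It is axiomatized by an inductively generated hierarchy of principles, and it is the logic of the finite simplified Veltman frames in which $xRySzRu$ implies $xRu$ and $xRySx$ never holds.

We also show that \ilal{} is PSPACE-complete, that it is not finitely axiomatizable, and that it is the interpretability logic of a single true theory. The semantic conjecture of Goris and Joosten turns out to be correct when the antecedents of its frame conditions are conjunctions, possibly infinite, of atomic statements.
\end{abstract}

\section{Introduction}

An interpretation of a theory $V$ in a theory $U$ is a translation that respects logical structure and takes theorems of $V$ to theorems of $U$. This is a syntactical notion, so a theory $T$ that codes syntax can reason about interpretations between its own finite extensions. The modal laws that $T$ verifies in this way make up its interpretability logic $\il(T)$.

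This logic depends on $T$. For Peano arithmetic it is \extil{M} \cite{Ber,Sha}, while for sound finitely axiomatized theories that prove the totality of superexponentiation it is \extil{P} \cite{Vis90}. Visser asked which laws are common to all reasonable theories; see \cite{JV00}. Goris and Joosten \cite{GJ} showed that this common part \ilal{} contains two infinite series of principles, and they conjectured a semantic description of it. The problem is still listed as open in \cite{JMV,FJNP}. We solve it as follows, where \extil{N} is the logic of Definition~\ref{def:nested}.

\begin{theorem}\label{thm:main}
For every modal formula $A$ the following are equivalent.
\begin{enumerate}
\item $A\in\ilal$.
\item $\extil{N}\vdash A$.
\item $A$ is valid on every finite frame $\langle W,R,S\rangle$ in which $S$ is a preorder containing $R$, $xRySzRu$ implies $xRu$, and $xRySx$ never holds.
\end{enumerate}
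\end{theorem}

The idea is that a model of a weak theory carries two pieces of $\Sigma_1$ information: what is true in the whole model, and what is true on all of its definable cuts. Provability is evaluated in the first, but interpretations need only preserve the second. For the lower bound we keep track of the second piece through arbitrarily nested arguments (Section~\ref{sec:nested}). For the upper bound we build theories in which the two pieces are prescribed separately (Section~\ref{sec:compl}). Section~\ref{sec:core} compares the result with earlier work and draws consequences.

\section{Preliminaries}

\subsection{Arithmetic}

We use the setting of \cite{GJ}. Theories are in the language of arithmetic, extend Buss's \sot, and have a poly-time set of axioms. We write $U\rhd V$ for the formalized statement that some translation takes all theorems of $V$ to theorems of $U$. For a fixed theory $T$, we write $\Box$ for provability in $T$ and $\varphi\rhd\psi$ for $(T+\varphi)\rhd(T+\psi)$.

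A \emph{cut} is a formula that $T$-provably defines an initial segment containing $0$ and closed under successor, $+$, $\times$ and $\omega_1$. Every cut provably satisfies \sot. The quantifiers $\forallcut$ and $\existscut$ range, inside the theory, over possibly non-standard cuts. By $\varphi^J$ we denote the relativization of $\varphi$ to $J$, and $\Box^J\varphi$ stands for $(\Box\varphi)^J$. We omit the dots that mark numerals.

Let $\Sigma$ be the class of sentences that are \sot-provably equivalent to an $\exists\Sigma^b_1$ sentence. It is closed under conjunction, and its members persist from a cut to any larger cut. The following facts are standard; see \cite[Section 2]{GJ} and \cite{Pud,Vis91,JV00,Joo}.

\begin{lemma}\label{lem:facts}
Let $\sigma\in\Sigma$. Then \sot{} proves the following, for all sentences $\varphi,\psi,\chi$.
\begin{enumerate}
\item[\textup{(A0)}] The relation $\rhd$ is transitive; $\Box(\varphi\to\psi)$ implies $\varphi\rhd\psi$; if $\varphi\rhd\chi$ and $\psi\rhd\chi$, then $\varphi\vee\psi\rhd\chi$; and $\varphi\rhd\bot$ is equivalent to $\Box\neg\varphi$.
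\item[\textup{(A1)}] \textup{(Outside big, inside small)} $\forallcut J\,\forall x\,\Box(x\in J)$ and $\Box\varphi\to\forallcut J\,\Box\Box^J\varphi$.
\item[\textup{(A2)}] \textup{(Henkin construction)} $\forallcut J\,(\Diamond^J\varphi\rhd\varphi)$.
\item[\textup{(A3)}] \textup{(Pudl\'ak's lemma)} $\varphi\rhd\psi\to\forallcut I\,\existscut J\,(\varphi\wedge\sigma^J\rhd\psi\wedge\sigma^I)$.
\end{enumerate}
\end{lemma}

In \cite{GJ}, (A3) is stated for $\sigma$ of the form $\Box\gamma$. That form plays no role: Pudl\'ak's cut $J$ is definably isomorphic to an initial segment of the interpreted copy of $I$, and $\sigma$ persists upwards. We also need the known version of L\"ob's theorem on a cut (cf.\ \cite{Pud,JV04}).

\begin{lemma}\label{lem:lob}
$T\vdash\forallcut J\,(\varphi\rhd\varphi\wedge\Box^J\neg\varphi)$.
\end{lemma}

\begin{proof}
Reason in $T$. The predicate $\Box^J$ satisfies L\"ob's derivability conditions. Necessitation is (A1), and distribution holds since $J$ is a cut. For $\Box^J\chi\to\Box^J\Box^J\chi$ we apply (A1) inside $J$, which provably contains the code of $\chi$ and a proof that $J$ is a cut. The usual fixed point argument now gives $\Box\big(\Diamond^J\varphi\to\Diamond^J(\varphi\wedge\Box^J\neg\varphi)\big)$. So $\varphi$ provably implies $(\varphi\wedge\Box^J\neg\varphi)\vee\Diamond^J(\varphi\wedge\Box^J\neg\varphi)$, and we conclude by (A2) and (A0).
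\end{proof}

\subsection{Modal interpretability logics}

Modal formulas are built with the connectives, $\Box$ and $\rhd$. Here $\rhd$ binds weaker than $\wedge$ and $\vee$, and stronger than $\to$. The logic \il{} extends the provability logic $\mathbf{GL}$, with Modus Ponens and Necessitation, by the schemata
\begin{gather*}
\Box(A\to B)\to A\rhd B,\qquad (A\rhd B)\wedge(B\rhd C)\to A\rhd C,\qquad \Diamond A\rhd A,\\
(A\rhd C)\wedge(B\rhd C)\to A\vee B\rhd C,\qquad A\rhd B\to(\Diamond A\to\Diamond B).
\end{gather*}
It proves $\Box A\leftrightarrow\neg A\rhd\bot$, so we may treat $\Box$ as defined. Extensions of \il{} are named after the added schemata. We shall meet
\[
\begin{array}{ll@{\qquad}ll}
\mathsf M: & A\rhd B\to A\wedge\Box C\rhd B\wedge\Box C, & \mathsf P: & A\rhd B\to\Box(A\rhd B),\\
\mathsf R: & A\rhd B\to\neg(A\rhd\neg C)\rhd B\wedge\Box C, & \mathsf W: & A\rhd B\to A\rhd B\wedge\Box\neg A.
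\end{array}
\]

A \emph{realization} $*$ in $T$ maps variables to sentences, commutes with the connectives, and reads $\Box$ and $\rhd$ as above. We put
\[
\il(T):=\{A\mid T\vdash A^*\text{ for all }*\},\qquad \ilal:=\bigcap_T\il(T).
\]
Each $\il(T)$ contains \il{} and is closed under its rules.

\begin{theorem}[Berarducci \cite{Ber}, Shavrukov \cite{Sha}]\label{thm:bs}
$\il(\pa)=\extil{M}$.
\end{theorem}

\subsection{Relational semantics}

We write $x(R\cmp S)z$ if $xRySz$ for some $y$, and $R[w]:=\{y\mid wRy\}$. A \emph{Veltman frame} $\langle W,R,\{S_w\}_{w\in W}\rangle$ has a transitive and conversely well-founded relation $R$ and, for each $w$, a preorder $S_w$ on $R[w]$ that contains the restriction of $R$. We have $w\Vdash A\rhd B$ iff for each $y\in R[w]$ with $y\Vdash A$ there is $z\Vdash B$ with $yS_wz$.

An \emph{$\mathsf M$-frame} satisfies $yS_xzRu\Rightarrow yRu$, and a \emph{$\mathsf P$-frame} satisfies $xRyRzS_xu\Rightarrow zS_yu$. The logics \extil{M} and \extil{P} are sound and complete for these classes \cite{JV90}. The principle $\mathsf W$ is valid on a frame iff each $S_w\cmp R$ is conversely well-founded \cite{Vis97}.

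Of the two series of \cite{GJ} we only need the following. Let $\mathcal G_0(x,y,z)$ say that $zRu$ implies $yS_xu$. Let $\mathcal G_{n+1}(x,y,z)$ say in addition that $zRuS_xv$ implies $\mathcal G_n(z,u,v)$.

\begin{theorem}[Goris and Joosten \cite{GJ}]\label{thm:gj}
The slim series $\mathsf R_n$ and the broad series $\mathsf R^n$ belong to \ilal. A frame validates all $\mathsf R_n$ iff $wRxRyS_wz$ implies $\mathcal G_n(x,y,z)$ for all $n$. It validates $\mathsf R^n$ iff
\[
x_{n+1}Rx_n\cdots Rx_0Ry_0S_{x_1}y_1\cdots S_{x_{n+1}}y_{n+1}Ru\ \Rightarrow\ y_0S_{x_0}u.
\]
\end{theorem}

Following Visser \cite{Vis90}, we also use frames with a single relation $S$. A \emph{simplified frame} is a finite structure $\langle W,R,S\rangle$ where $R$ is a strict partial order and $S$ is a preorder containing $R$. We regard it as a Veltman frame by letting $S_w$ be the restriction of $S$ to $R[w]$. It is an $\mathsf M$-frame if $S\cmp R\subseteq R$, and a $\mathsf P$-frame if $R\cmp S\subseteq R$. The frames of Theorem~\ref{thm:main} arise from a common weakening of these two conditions.

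\begin{definition}
A \emph{core frame} is a simplified frame in which $R\cmp S\cmp R\subseteq R$ and $R\cmp S$ is irreflexive. It is \emph{tight} if moreover $R=(R\cmp S)\cap(S\cmp R)$.
\end{definition}

Tightness is the analogue for simplified frames of the pencil condition discussed in \cite{FJNP}.

\section{A nested hierarchy of principles}\label{sec:nested}

In this section we define the principles, give a frame condition that guarantees their validity, and prove them arithmetically sound.

\subsection{A nested hierarchy}

A \emph{context} of length $k\geq0$ is a sequence $\Gamma=(X_1,E_1,F_1)\cdots(X_k,E_k,F_k)$, where the $X_j$ are sets of modal formulas and the $E_j,F_j$ are modal formulas. It describes $k$ nested attempts to refute a statement $E_j\rhd F_j$ at a world where $X_j$ holds. Informally, $\Ex_i(\Gamma)$ will collect the formulas that cannot hold at a world that is reached in the last attempt and is a successor of the first $i$ of these worlds.

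\begin{definition}\label{def:nested}
The sets $\Ex_i(\Gamma)$, for all contexts $\Gamma$ and $0\leq i\leq k$ where $k$ is the length of $\Gamma$, are generated simultaneously by the following rules.
\begin{enumerate}
\item[\textup{(E1)}] $\bot\in\Ex_0(\Gamma)$, each $\Ex_i(\Gamma)$ is closed under $\vee$, and $\Ex_i(\Gamma)\subseteq\Ex_{i+1}(\Gamma)$ for $i<k$.
\item[\textup{(E2)}] $F_i\in\Ex_i(\Gamma)$ for $1\leq i\leq k$, and $E_i\in\Ex_{i+1}(\Gamma)$ for $1\leq i<k$.
\item[\textup{(E3)}] If $i\geq1$, $(A\rhd B)\in X_i$ and $B\in\Ex_i(\Gamma)$, then $A\in\Ex_i(\Gamma)$.
\item[\textup{(E4)}] If $X$ is finite and $E\in\Ex_{k+1}\big(\Gamma\,(X,E,F)\big)$, then $\bigwedge X\wedge\neg(E\rhd F)\in\Ex_0(\Gamma)$.
\end{enumerate}
Let $\varepsilon$ be the empty context. The set $\mathsf N_n$ consists of the formulas $\neg D$ such that $D\in\Ex_0(\varepsilon)$ can be derived using only contexts of length at most $n$. The logic \extil{N} is \il{} together with all $\mathsf N_n$.
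\end{definition}

Thus the new axioms amount to the formulas $\bigwedge X\to E\rhd F$ with $X$ finite and $E\in\Ex_1((X,E,F))$. Note that a derivation uses only finitely many members of each $X_j$, and remains a derivation when the other members are dropped.

We illustrate the rules on two known principles, omitting empty conjunctions. In both cases $X:=\{A\rhd B,\ B\rhd F\vee D\}$, and the second member of $X$ is a theorem of \il.

For $\mathsf W$, let $F:=B\wedge\Box\neg A$, $D:=\neg(A\rhd\bot)$ and $\Gamma:=(X,A,F)$. By (E2) we have $A\in\Ex_2(\Gamma\,(\emptyset,A,\bot))$, so $D\in\Ex_0(\Gamma)$. Then $F\vee D$, $B$ and $A$ successively enter $\Ex_1(\Gamma)$.

For $\mathsf R$, let $E:=\neg(A\rhd\neg C)$, $F:=B\wedge\Box C$, $D:=\neg(\neg C\rhd\bot)$ and $\Gamma:=(X,E,F)(\emptyset,A,\neg C)$. We have $\neg C\in\Ex_3(\Gamma\,(\emptyset,\neg C,\bot))$, so $D\in\Ex_0(\Gamma)$. As before $A\in\Ex_1(\Gamma)\subseteq\Ex_2(\Gamma)$, and (E4) and (E1) give $E\in\Ex_1((X,E,F))$.

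\subsection{Frame conditions}

The results of this subsection are only used in Section~\ref{sec:core}. A \emph{position} of length $k$ in a Veltman frame is a triple $(s;v,i)$, with $s=(w_1,c_1,\ldots,w_k,c_k)$ and $i\leq k$, that arises from some $(\varepsilon;v_0,0)$ by finitely many moves of two kinds:
\begin{itemize}
\item from $(s;v,i)$ to $(s,v,c;\,c,k+1)$, where $vRc$;
\item from $(s;v,i)$ to $(s;z,j)$, where $1\leq j\leq i$ and $vS_{w_j}z$.
\end{itemize}
We call $v$ the \emph{current} world. The frame satisfies $\mathcal N_n$ if there are conversely well-founded relations $<_w$, for $w\in W$, such that in all positions of length at most $n$
\begin{equation}\label{eq:cond}
c_jS_{w_j}v\ \text{ for }1\leq j\leq i,\qquad c_j<_{w_j}v\ \text{ for }1\leq j<i.
\end{equation}
If $i\geq1$, then $w_iRv$ in any frame. When we check \eqref{eq:cond} by induction on the number of moves, the case $j=i$ is automatic: it is trivial after a move of the first kind, and follows by transitivity after a move of the second kind.

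\begin{lemma}\label{lem:framesound}
If a frame satisfies $\mathcal N_n$, then it validates $\mathsf N_n$.
\end{lemma}

\begin{proof}
Fix a valuation. Call $c$ an $(E,F)$-witness for $w$ if $wRc\Vdash E$ and no $S_w$-successor of $c$ forces $F$. A position \emph{fits} a context of the same length if, for each $j$, $w_j\Vdash X_j$ and $c_j$ is $<_{w_j}$-maximal among the $(E_j,F_j)$-witnesses for $w_j$. We show by induction on derivations with contexts of length at most $n$ that, if $D\in\Ex_i(\Gamma)$ and $(s;v,i')$ fits $\Gamma$ with $i'\geq i$, then $v\nVdash D$. For $\Gamma=\varepsilon$ this is the lemma.

Rule (E1) is clear. For (E2), $c_iS_{w_i}v$ gives $v\nVdash F_i$. If $i'>i$ and $v\Vdash E_i$, then $v$ is an $(E_i,F_i)$-witness for $w_i$ with $c_i<_{w_i}v$, against maximality. For (E3), suppose $v\Vdash A$. As $w_iRv$, there is $z\Vdash B$ with $vS_{w_i}z$, and $(s;z,i)$ contradicts the induction hypothesis. For (E4), suppose $v\Vdash\bigwedge X\wedge\neg(E\rhd F)$ and pick a maximal $(E,F)$-witness $c$ for $v$. Then $(s,v,c;\,c,k+1)$ fits $\Gamma\,(X,E,F)$, and $c\Vdash E$ contradicts the induction hypothesis.
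\end{proof}

\begin{lemma}\label{lem:mp}
All $\mathsf M$-frames and all $\mathsf P$-frames satisfy every $\mathcal N_n$, with $S_w\cmp R$ as $<_w$.
\end{lemma}

\begin{proof}
In an $\mathsf M$-frame, $S_w\cmp R\subseteq R$ is conversely well-founded, and moves can only shrink $R[v]$. For $j<i$ the world $w_i$ was current no earlier than $c_j$, so $v\in R[w_i]\subseteq R[c_j]$. As $w_jRc_j$, this gives \eqref{eq:cond}.

In a $\mathsf P$-frame, a chain $y_0S_wz_0Ry_1S_wz_1R\cdots$ yields $z_0Rz_1R\cdots$, so it is finite. By induction on the number of moves, $c_jS_{w_j}v$ for all $j\leq k$, and $c_jS_{w_j}w_l$ for $j<l\leq k$. Moves of the first kind clearly preserve this. Consider a move $vS_{w_l}z$. For $j=l$ we use transitivity, and for $j<l$ we have $c_jS_{w_j}w_lRz$. For $j>l$ we have $w_lRw_jRvS_{w_l}z$, whence $vS_{w_j}z$. Finally, $c_jS_{w_j}w_iRv$ for $j<i$.
\end{proof}

\subsection{Arithmetical soundness}

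Fix a theory $T$. For sentences $\varphi,\psi$ and $\sigma\in\Sigma$ we define
\[
\varphi\rhd_\sigma\psi:=\existscut J\,(\varphi\wedge\sigma^J\rhd\psi),\qquad
\Rf(\varphi,\sigma):=\existscut J\,\Box\neg(\varphi\wedge\sigma^J).
\]
The point is that $\Rf(\varphi,\sigma)$ is again in $\Sigma$, so it can itself serve as a subscript. Particular iterates of this kind occur as the formulas $\mathcal H_k$ in \cite{GJ}. Clearly, $\varphi\rhd_\sigma\psi$ is preserved when $\sigma$ is strengthened over \sot.

\begin{lemma}\label{lem:sub}
For all sentences $\varphi,\varphi',\psi,\chi$ and $\sigma,\tau\in\Sigma$, the theory $T$ proves:
\begin{enumerate}
\item each of $\varphi\rhd\psi$ and $\Rf(\varphi,\sigma)$ implies $\varphi\rhd_\sigma\psi$;
\item $(\varphi\rhd_\sigma\psi)\wedge(\varphi'\rhd_\tau\psi)\to(\varphi\vee\varphi')\rhd_{\sigma\wedge\tau}\psi$;
\item $(\varphi\rhd\varphi')\wedge(\varphi'\rhd_\sigma\psi)\to\varphi\rhd_\sigma\psi$;
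\item $(\chi\rhd_\tau\psi)\wedge(\varphi\rhd_{\sigma\wedge\Rf(\chi,\tau)}\psi)\to\varphi\rhd_\sigma\psi$;
\item $\varphi\rhd_{\Box\neg\varphi}\psi\to\varphi\rhd\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items 1 and 2 follow from (A0), where for 2 we intersect the two cuts. Item 3 follows from (A3), and item 5 from Lemma~\ref{lem:lob}.

For item 4, reason in $T$ and take cuts $K$ and $J$ with
\[
\chi\wedge\tau^K\rhd\psi\qquad\text{and}\qquad\varphi\wedge\sigma^J\wedge\Rf(\chi,\tau)^J\rhd\psi.
\]
By (A1) it is provable that $J$ contains the code of $K$ and a proof that $K$ is a cut. Hence $\Box\big(\neg\Rf(\chi,\tau)^J\to\Diamond^J(\chi\wedge\tau^K)\big)$. By (A2) we obtain $\neg\Rf(\chi,\tau)^J\rhd\chi\wedge\tau^K$, so $\neg\Rf(\chi,\tau)^J\rhd\psi$. A case distinction by (A0) gives $\varphi\wedge\sigma^J\rhd\psi$.
\end{proof}

For a model $M$ of $T$, let $P(M,\varphi,\psi)\subseteq\Sigma$ be the set of finite conjunctions of members of
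\[
\{\Box\neg\varphi\}\cup\{\Rf(\chi,\tau)\mid\chi\text{ a sentence},\ \tau\in\Sigma,\ M\models\chi\rhd_\tau\psi\}.
\]

\begin{lemma}\label{lem:strip}
If $M\models\varphi\rhd_\sigma\psi$ for some $\sigma\in P(M,\varphi,\psi)$, then $M\models\varphi\rhd\psi$.
\end{lemma}

\begin{proof}
We may assume that $\Box\neg\varphi$ is a conjunct of $\sigma$. Remove the other conjuncts one at a time by Lemma~\ref{lem:sub}.4, and apply Lemma~\ref{lem:sub}.5.
\end{proof}

\begin{theorem}\label{thm:sound}
$\extil{N}\subseteq\il(T)$ for every theory $T$.
\end{theorem}

\begin{proof}
Fix a realization; we identify modal formulas with their images. A \emph{chain} for a context $\Gamma$ of length $k$ is a sequence $M_1,\ldots,M_k$ of models of $T$ such that $M_j\models X_j$ for $j\leq k$ and $M_{j+1}\models P_j$ for $1\leq j<k$. Here $P_j:=P(M_j,E_j,F_j)$, and we put $P_0:=\{\top\}$. We prove by induction on derivations that, if $D\in\Ex_i(\Gamma)$, then for every chain for $\Gamma$
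\[
\begin{array}{ll}
T+P_k\vdash\neg D & \text{if }i=0,\\[2pt]
M_i\models D\rhd_\sigma F_i\ \text{ for some }\sigma\in P_k\quad & \text{if }i\geq1.
\end{array}
\]
For $\Gamma=\varepsilon$ this says that $T$ proves the new axioms, which suffices.

(E1) The case of $\bot$ is trivial, and disjunctions are handled by logic and Lemma~\ref{lem:sub}.2. For the inclusion with $i=0$, take $\sigma\in P_k$ with $T\vdash\neg(D\wedge\sigma)$. Using the cut of all numbers we get $T\vdash\Rf(D,\sigma)$, so $M_1\models D\rhd_\sigma F_1$. For $i\geq1$, suppose $M_i\models D\rhd_\sigma F_i$ with $\sigma\in P_k$. Then $\Rf(D,\sigma)$ belongs to $P_i$ and therefore holds in $M_{i+1}$. So $M_{i+1}\models D\rhd_\sigma F_{i+1}$.

(E2) We have $M_i\models F_i\rhd F_i$. For $i<k$ we have $M_{i+1}\models\Box\neg E_i$, so $M_{i+1}\models E_i\rhd F_{i+1}$. In both cases any $\sigma\in P_k$ will do.

(E3) This is Lemma~\ref{lem:sub}.3 in $M_i$.

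(E4) Let $M$ be any model of $T+P_k+X$. Then $M_1,\ldots,M_k,M$ is a chain for $\Gamma\,(X,E,F)$. By the induction hypothesis, $M\models E\rhd_\sigma F$ for some $\sigma\in P(M,E,F)$. So $M\models E\rhd F$ by Lemma~\ref{lem:strip}. By the completeness theorem, $T+P_k\vdash\bigwedge X\to E\rhd F$.
\end{proof}

\section{Completeness of the hierarchy}\label{sec:compl}

We first turn an underivable formula into a countermodel on a core frame, and then turn such a countermodel into a theory.

\subsection{Modal completeness}

The construction below develops the method of critical successors of de Jongh and Veltman \cite{JV90}.

\begin{theorem}\label{thm:modal}
If $\extil{N}\nvdash A$, then $A$ fails on a tight core frame.
\end{theorem}

\begin{proof}
Let $\Phi$ be the set of subformulas of $A$. We generate worlds by recursion. Each world $y$ has a maximal \extil{N}-consistent set $\nu(y)$, a \emph{stack} $s(y)=(w_1,E_1,F_1)\cdots(w_k,E_k,F_k)$ in which the $w_j$ are earlier worlds, and a \emph{level} $\ell(y)\leq k$. A stack $s$ yields a context $\Gamma_s$ if we replace each $w_j$ by $\nu(w_j)$. We maintain that
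\begin{equation}\label{eq:inv}
\nu(y)\cap\Ex_{\ell(y)}(\Gamma_{s(y)})=\emptyset.
\end{equation}
The root has the empty stack, level $0$, and a set containing $\neg A$. It satisfies \eqref{eq:inv} by the axioms of \extil{N}.

Given a world $w$ and $(E\rhd F)\in\Phi\setminus\nu(w)$, form the stack $s:=s(w)\,(w,E,F)$, say of length $k$. For each $i$ with $1\leq i\leq k$ and each $B\in\Phi\setminus\Ex_i(\Gamma_s)$ we add a world with stack $s$ and level $i$, whose set contains $B$ and is disjoint from $\Ex_i(\Gamma_s)$. Such a set exists. Otherwise, by (E1), we would have $\extil{N}\vdash B\to D$ for some $D\in\Ex_i(\Gamma_s)$. Then $(B\rhd D)\in\nu(w_i)$, and (E3) would give $B\in\Ex_i(\Gamma_s)$.

We have $E\notin\Ex_k(\Gamma_s)$. Otherwise, by (E4), there would be a finite $X\subseteq\nu(w)$ such that $\bigwedge X\wedge\neg(E\rhd F)$ lies both in $\Ex_0(\Gamma_{s(w)})$ and in $\nu(w)$, against \eqref{eq:inv}. By (E2) and (E1) it follows that $E$ differs from $E_1,\ldots,E_{k-1}$. So stacks have length at most $|\Phi|$, and the set $W$ of worlds is finite.

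For each stack $s=(w_1,E_1,F_1)\cdots(w_k,E_k,F_k)$ that we formed, the following hold.
\begin{enumerate}
\item[(T1)] Some world $y$ with stack $s$ and level $k$ has $E_k\in\nu(y)$.
\item[(T2)] If $s(y)=s$ and $1\leq j\leq\ell(y)$, then $F_j\notin\nu(y)$.
\item[(T3)] If $s(y)=s$, $1\leq j\leq\ell(y)$, $(B\rhd C)\in\Phi\cap\nu(w_j)$ and $B\in\nu(y)$, then some world $z$ with stack $s$ and level $j$ has $C\in\nu(z)$.
\end{enumerate}
We have just seen (T1), and (T2) follows from \eqref{eq:inv}. In (T3) we have $B\notin\Ex_j(\Gamma_s)$ by \eqref{eq:inv}, so $C\notin\Ex_j(\Gamma_s)$ by (E3).

Let $ySz$ iff $s(y)$ is an initial segment of $s(z)$. Let $wRy$ iff $w$ is among the first $\ell(y)$ worlds of $s(y)$. Note that if $w$ occurs in a stack, then the part before it is $s(w)$. So $S$ is a preorder containing $R$, and $R\cmp S$ increases the length of stacks and is irreflexive. If $w(R\cmp S)u$, then $w$ occurs in $s(u)$, at place $|s(w)|+1$. If $w(S\cmp R)u$, then $|s(w)|+1\leq\ell(u)$. Hence $R=(R\cmp S)\cap(S\cmp R)$. As $R\cmp S\cmp R$ is contained in both $R\cmp S$ and $S\cmp R$, it is contained in $R$. In particular $R$ is transitive, and we have a tight core frame.

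Let $y\Vdash p$ iff $p\in\nu(y)$. We show by induction that $y\Vdash B$ iff $B\in\nu(y)$, for $B\in\Phi$. Only the case of $B\rhd C$ needs attention. If $(B\rhd C)\in\nu(w)$ and $wRy\Vdash B$, then (T3) provides $z\Vdash C$ with $wRz$ and $ySz$. If $(B\rhd C)\notin\nu(w)$, then (T1) provides $y\Vdash B$ with $wRy$ and $s(y)=s(w)\,(w,B,C)$. Whenever $yS_wz$, the triple $(w,B,C)$ is among the first $\ell(z)$ entries of $s(z)$, so $z\nVdash C$ by (T2). Thus $A$ fails at the root.
\end{proof}

\subsection{Arithmetical completeness}

Let a model on a core frame $\langle W,R,S\rangle$ be given, with $y_0\nVdash A$. We shall reduce to Theorem~\ref{thm:bs} by splitting each world $w$ in two. One copy will describe a definable cut and the other the whole model.

Take new variables $p_y$ for $y\in W$. Put $q_y:=p_y\wedge\bigwedge_{z\neq y}\neg p_z$, and $q_X:=\bigvee_{y\in X}q_y$ for $X\subseteq W$. For $w\in W$, let $\delta_w$ be the conjunction, over all $X,Y\subseteq W$, of the following formulas: $q_X\rhd q_Y$ if each $y\in X\cap R[w]$ has an $S_w$-successor in $Y$, and $\neg(q_X\rhd q_Y)$ otherwise.

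\begin{lemma}\label{lem:split}
The formula $\Diamond q_{y_0}\wedge\bigwedge_{w\in W}(q_w\rhd\delta_w)$ is consistent with \extil{M}.
\end{lemma}

\begin{proof}
Add to $W$ a copy $w^+$ of each $w\in W$, and a root $r$. Let $R'$ consist of the pairs $(r,a)$ with $a\neq r$, the pairs $(w,u)$ with $w(S\cmp R)u$, and the pairs $(w^+,u)$ with $wRu$. Since $R\cmp S\cmp R\subseteq R$, the relation $R'$ is transitive. Since $R\cmp S$ is irreflexive, so is $R'$.

Let $S'$ be the least preorder containing $S$, $R'$ and all pairs $(w,w^+)$. For each generating pair $(a,b)$ we have $R'[b]\subseteq R'[a]$. So $S'\cmp R'\subseteq R'$, and we have an $\mathsf M$-frame. The restriction of $S'$ to $W$ is $S$, because $S\cmp R\subseteq S$ and a step from $w$ through $w^+$ back into $W$ is an $R$-step.

Make $p_y$ true at $y$ only. As $R'[w^+]=R[w]$, we have $w^+\Vdash\delta_w$. As $wS'w^+$, the formula holds at $r$.
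\end{proof}

By Theorem~\ref{thm:bs} there are a realization in \pa{} and a model $M_0$ of \pa{} in which this formula holds. From now on $q_w$, $q_X$ and $\delta_w$ denote the corresponding arithmetical sentences. Fix $n\geq1$, and choose $k$ so large that all $\delta_w$ and a finite axiomatization of \isig{n} are logically equivalent to $\Sigma_k$ sentences. Define
\[
\kappa:=\bigwedge_{w\in W}\big(q_w\to\Con(\isig{k+1}+\delta_w)\big),\qquad\pi:=\Box_{\pa}\kappa,\qquad U:=\pa+q_W+\kappa+\pi.
\]
Verifiably in \pa, the theory $\pa+\delta_w$ proves $\Con(\isig{k+1}+\delta_w)$, and interpretability between extensions of \pa{} implies $\Pi_1$-conservativity \cite{HP}. So $M_0\models\pi$. Since $\pi$ is $\Sigma_1$, we also have
\begin{equation}\label{eq:same}
\isig1+\pi\vdash\text{``$U$ and $\pa+q_W$ have the same theorems''}.
\end{equation}
Hence $M_0\models\Con(U+q_{y_0})$, and so $U+q_{y_0}$ is consistent.

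Next we build, inside $U$, an end extension in which the original universe is definable. We use the models of $\Sigma_k$-definable elements of Paris and Kirby; see \cite[Chapter IV]{HP}. Let $\mathsf{Sat}$ be the usual $\Sigma_k$ satisfaction predicate for $\Sigma_k$ formulas with one free variable. Let $\mathsf{Def}(e,z)$ say that $z$ is the unique number with $\mathsf{Sat}(e,z)$, and put
\[
J(x):=\exists z\,\forall e{<}x\ \neg\mathsf{Def}(e,z).
\]

\begin{lemma}\label{lem:hull}
There is an interpretation $K$ such that $U$ proves the following. The structure $K$ satisfies $\isig n+\pi$, and it satisfies $\delta_w$ for the unique $w$ such that $q_w$. Moreover, $J$ defines in $K$ an initial segment that is definably isomorphic to the universe.
\end{lemma}

\begin{proof}
Reason in $U$, call the universe $V$, and take the $w$ with $q_w$. By $\kappa$ and the arithmetized completeness theorem there is a definable model $M$ of $\isig{k+1}+\delta_w$ with a definable satisfaction relation. We identify $V$ with the initial segment of $M$ given by the numerals.

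Let $K$ consist of the elements of $M$ that are defined in $M$, without parameters, by a $\Sigma_k$ formula in the sense of $V$. It contains $V$ and is closed under the arithmetical operations. The least witness of a $\Pi_{k-1}$ formula with parameters from $K$ is again in $K$, so $K$ is a $\Sigma_k$-elementary substructure of $M$. Thus $K\models\isig n+\delta_w$. Also $K\models\pi$, since $\pi$ is $\Sigma_1$ and holds in $V$.

The formula $\mathsf{Sat}$ is absolute between $K$ and $M$, and $M$ satisfies the Tarski biconditionals for all $\Sigma_k$ formulas of $V$. So for each $z\in K$ there is $e\in V$ with $K\models\mathsf{Def}(e,z)$. Hence $J(x)$ fails in $K$ for all $x\notin V$. If $x\in V$, then each $e<x$ defines at most one element. By the pigeonhole principle in $V$, some $z\leq x$ is defined by none of them, so $K\models J(x)$.
\end{proof}

\begin{theorem}\label{thm:arith}
Let $n\geq1$. If $A$ fails on a core frame, then $A\notin\il(T)$ for some theory $T$ extending \isig n.
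\end{theorem}

\begin{proof}
With the notation above, let $T$ have the following poly-time set of axioms:
\begin{itemize}
\item $\isig n$ and $\pi$;
\item $J$ is an initial segment containing $0$ and closed under successor, $+$ and $\times$;
\item $\varphi^J$, for each axiom $\varphi$ of $U$;
\item $q_w^J\to\delta_w$, for each $w\in W$.
\end{itemize}
For each sentence $\varphi$, relativization to $J$ interprets $U+\varphi$ in $T+\varphi^J$. The isomorphism of Lemma~\ref{lem:hull} gives $U\vdash\varphi\leftrightarrow(\varphi^J)^K$, by proofs that are primitive recursive in $\varphi$. Hence $K$ interprets $T+\varphi^J$ in $U+\varphi$. As $J$ and $K$ are fixed, both facts are verifiable in \isig1. Together with \eqref{eq:same}, and since $q_X$ and $q_Y$ imply $q_W$, this yields
\begin{equation}\label{eq:transfer}
T\vdash\ (T+q_X^J)\rhd(T+q_Y^J)\ \leftrightarrow\ (\pa+q_X)\rhd(\pa+q_Y)
\end{equation}
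for all $X,Y\subseteq W$.

Write $[B]:=\{y\in W\mid y\Vdash B\}$, and define a realization in $T$ by $p^\sharp:=q_{[p]}^J$. We claim that $T\vdash B^\sharp\leftrightarrow q_{[B]}^J$ for all $B$. The Boolean cases hold because $T$ proves that exactly one $q_w^J$ is true. By the induction hypothesis and \eqref{eq:transfer}, $(B\rhd C)^\sharp$ is $T$-equivalent to $(\pa+q_{[B]})\rhd(\pa+q_{[C]})$. This sentence is a conjunct of $\delta_w$ if $w\Vdash B\rhd C$, and its negation is a conjunct of $\delta_w$ otherwise. Since $T\vdash q_w^J\to\delta_w$, the claim follows.

So $T+q_{y_0}^J\vdash\neg A^\sharp$. This theory is interpretable in the consistent theory $U+q_{y_0}$, whence $T\nvdash A^\sharp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The frames in item 3 are exactly the core frames. Theorem~\ref{thm:sound} gives $2\Rightarrow1$, Theorem~\ref{thm:arith} gives $1\Rightarrow3$, and Theorem~\ref{thm:modal} gives $3\Rightarrow2$.
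\end{proof}

In particular \ilal{} is decidable, since both it and its complement are recursively enumerable. The theories of Theorem~\ref{thm:arith} need not be sound. We now show that no requirement of soundness changes the logic, using the flexible formulas of Mostowski and Kripke \cite{Mos,Kri}.

\begin{theorem}\label{thm:single}
For each $n\geq1$ there is a theory $T_\infty$ that extends \isig n, is true in the standard model, and has $\il(T_\infty)=\ilal$.
\end{theorem}

\begin{proof}
Enumerate the formulas $A_0,A_1,\ldots$ outside \ilal. The proof of Theorem~\ref{thm:bs} computes its realization from a finite countermodel. So from $i$ we can compute a theory $T_i$ and a realization $\sharp$ as in Theorem~\ref{thm:arith}, such that $V_i:=T_i+\neg A_i^\sharp$ is consistent.

By the fixed point lemma, take a $\Sigma_1$ formula $\rho(x)$ saying: a fixed search for a number $i$ and a $V_i$-proof of $\neg\rho(i)$ succeeds, and its first success has $i=x$. Then \isig1 proves that $\rho$ holds of at most one number. If the search succeeded, first with $i$, then $\rho(i)$ would be true and $V_i$ would be inconsistent. So each $\rho(i)$ is false and is consistent with $V_i$.

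Let $T_\infty$ consist of \isig n and all sentences $\rho(i)\to\varphi$ with $\varphi$ an axiom of $T_i$. We pad these with the computation of $T_i$ to make the axiom set poly-time. This theory is true. For each $i$, \isig1 verifies that $T_\infty+\rho(i)$ and $T_i+\rho(i)$ have the same theorems. By provable $\Sigma_1$-completeness, $T_i+\rho(i)$ then proves that $T_\infty$ and $T_i$ have the same theorems. By induction on $B$, it proves that the readings of $B^\sharp$ over $T_\infty$ and over $T_i$ are equivalent. Thus the consistent extension $V_i+\rho(i)$ of $T_\infty$ refutes the reading of $A_i^\sharp$ over $T_\infty$.
\end{proof}

\section{On the core interpretability logic \ilal}\label{sec:core}

Several finite axiomatizations of \ilal{} were conjectured and then refuted; see \cite{JV00,GJ11}. The lower bound \extil{RW} of \cite{GJ11} was raised in \cite{GJ} by the slim and the broad series. Joosten, Mikec and Visser \cite{JMV} gave a second soundness proof for both series, and Mikec \cite{Mik} studied further principles related to $\mathsf W$ and $\mathsf R$. From above, Visser \cite{Vis97} showed that \ilal{} is strictly contained in $\extil{M}\cap\extil{P}$.

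By Theorem~\ref{thm:main}, every principle of \ilal{} follows from the nested hierarchy, and candidates can be tested on core frames. For example, the principle $A\rhd B\to\Diamond A\wedge\Box\Box C\rhd B\wedge\Box C$ from \cite{JV00} is not in \ilal. To see this, let $S$ be the linear order $w,x,y,z,u$. Let $w$ be $R$-below all other points, and let $xRy$, $xRu$ and $zRu$. Make $A$ true at $y$ only, $B$ at $z$ only, and $C$ nowhere. Then the principle fails at $w$.

Next we check that the lower bound of \cite{GJ} was not exact.

\begin{theorem}
The principle
\[
A\rhd B\to(D\rhd A)\wedge\Diamond\big(\Diamond D\wedge(E\rhd\Diamond F)\big)\rhd B\wedge(E\rhd F)
\]
is in \ilal, but does not follow over \il{} from $\mathsf W$ and all $\mathsf R_n$ and $\mathsf R^n$.
\end{theorem}

\begin{proof}
In a model on a core frame, let $x_2\Vdash A\rhd B$ and $x_2Rx_1\Vdash D\rhd A$, and let $x_1Rx_0\Vdash\Diamond D\wedge(E\rhd\Diamond F)$. We find $x_0Ry_0S_{x_1}y_1S_{x_2}y_2\Vdash B$, and so $x_1S_{x_2}y_2$. If $y_2Ru\Vdash E$, then $x_0Ru$, so there are $v,t$ with $uSvRt\Vdash F$. Then $y_2Rt$ and $uSt$. Thus $y_2\Vdash E\rhd F$, and the principle is valid.

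Now take the least Veltman frame on nine points $x_2,x_1,x_0,y_0,y_1,y_2,u,v,t$ with
\begin{gather*}
x_2Rx_1Rx_0,\qquad x_iRy_i\ \ (i\leq2),\qquad y_2Ru,\qquad x_0Ru,\qquad x_0RvRt,\\
y_0S_{x_0}uS_{x_0}v,\qquad y_0S_{x_1}y_1S_{x_1}u,\qquad y_1S_{x_2}y_2.
\end{gather*}
Make $D,A,B,E,F$ true exactly at $y_0,y_1,y_2,u,t$ respectively. The principle fails at $x_2$, because $y_2Rt$ does not hold. All arrows respect the listed order of the points, so $\mathsf W$ is valid.

In Theorem~\ref{thm:gj}, only triples $(x,y,z)$ with $R[z]\neq\emptyset$ matter. Those with $wRxRyS_wz$ for some $w$ are
\[
(x_1,x_0,x_0),\quad(x_1,x_0,v),\quad(x_1,y_1,y_2),\quad(x_1,v,v),\quad(x_0,v,v).
\]
Each satisfies $\mathcal G_0$, and the only such triple called by the recursion for $\mathcal G_{n+1}$ is $(x_0,v,v)$. So all $\mathsf R_n$ are valid. The broad series asks for $\mathcal G_0$ at just one further triple, $(x_0,y_0,y_2)$, where it holds.
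\end{proof}

An infinite hierarchy cannot be avoided.

\begin{theorem}
\ilal{} is not axiomatizable over \il{} by finitely many schemata.
\end{theorem}

\begin{proof}
Finitely many members of \ilal{} follow from $\mathsf N_{n+1}$ for some $n\geq1$. By Lemma~\ref{lem:framesound} and Theorem~\ref{thm:gj}, it suffices to find a frame that satisfies $\mathcal N_{n+1}$ and refutes $\mathsf R^{n-1}$.

Its points are $x_0,\ldots,x_n,y_0,\ldots,y_n,u$, with heights $h(x_a):=-a$, $h(y_a):=1$ and $h(u):=2$. The relation $R$ is given by $x_aRx_b$ for $b<a$, $x_aRy_b$ for $b\leq a$, $x_aRu$ for $a\geq1$, and $y_nRu$. For $v,z\in R[w]$, let $vS_wz$ iff $v=z$, or $h(v)<h(z)$, or $(w,v,z)=(x_a,y_{a-1},y_a)$ for some $a$. This is a Veltman frame. It refutes $\mathsf R^{n-1}$, since $x_0Ru$ fails.

Let $v<_wz$ iff $h(v)<h(z)$. Consider a position of length at most $n+1$, and $1\leq j<i$. Moves never lower the height and $R$ raises it, so $h(w_j)<h(c_j)\leq h(w_i)<h(v)$. To obtain \eqref{eq:cond} it remains to see that $w_jRv$. If $w_i$ is some $x_b$, then $w_jRw_iRv$. Otherwise $w_i=y_n$ and $v=u$, and we are done unless $w_j=x_0$. In that case $c_j=y_0$, and the current world has moved from $y_0$ to $y_n$. This takes all the moves $y_{a-1}S_{x_a}y_a$ for $1\leq a\leq n$. So $x_0,\ldots,x_n,y_n$ all occur among the $w_l$, which exceeds the length of the position.
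\end{proof}

Nevertheless, \ilal{} is no harder to decide than \il, which is PSPACE-complete \cite{MPV}.

\begin{theorem}
\ilal{} is PSPACE-complete.
\end{theorem}

\begin{proof}
Since $\il\subseteq\ilal\subseteq\il(\pa)$, Solovay's theorem shows that the $\Box$-fragment of \ilal{} is $\mathbf{GL}$, which is PSPACE-hard \cite{Sve}.

For the upper bound, consider the proof of Theorem~\ref{thm:modal}. Once the worlds are generated, it uses only (T1)--(T3) and the fact that each $\nu(y)\cap\Phi$ respects the Boolean connectives. So $A\notin\ilal$ iff there is a system of stacks and worlds, labelled by such subsets of $\Phi$, with the following properties. The label of the root omits $A$; a stack is formed for each $w$ and each $(E\rhd F)\in\Phi\setminus\nu(w)$; stacks have length at most $|\Phi|$ and carry at most $|\Phi|^2$ worlds; and (T1)--(T3) hold. These last conditions refer only to one stack and the worlds it carries. So the system can be guessed and checked depth first in polynomial space, and Savitch's theorem applies.
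\end{proof}

Finally we turn to the conjecture of \cite{GJ}. It says that \ilal{} is the logic of the class $\All$ of those Veltman frames that satisfy every implication $F(x,y,z)\to yS_xz$ which holds in all $\mathsf M$-frames and all $\mathsf P$-frames. Some restriction on $F$ is needed. If $F$ may say that the frame is neither an $\mathsf M$-frame nor a $\mathsf P$-frame, then $\All$ is the union of these two classes, because $xS_xx$ never holds. Its logic is then $\extil{M}\cap\extil{P}$, which differs from \ilal.

The conditions of Theorem~\ref{thm:gj} suggest the restriction. A \emph{positive implication} is the universal closure of $\bigwedge\Delta\to yS_xz$, where $\Delta$ is a possibly infinite set of atomic statements $uRv$ and $uS_wv$. Let $\All^+$ be defined like $\All$, using positive implications only. For a finite frame, membership in $\All^+$ depends only on the implications with finite $\Delta$, since we may take for $\Delta$ the set of all atomic statements true in the frame.

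\begin{theorem}
\ilal{} is the logic of $\All^+$, and also the logic of the finite frames in $\All^+$.
\end{theorem}

\begin{proof}
Let $\mathcal F\in\All^+$. We show that it satisfies every $\mathcal N_n$, so that it validates \ilal{} by Lemma~\ref{lem:framesound} and Theorem~\ref{thm:main}. The moves leading to a position form a set of atomic statements. So the first half of \eqref{eq:cond} consists of positive implications, and it holds in $\mathcal F$ by Lemma~\ref{lem:mp}.

Let $\Delta$ be the set of all atomic statements true in $\mathcal F$, with the worlds as variables. The implication $\bigwedge\Delta\to xS_xx$ fails in $\mathcal F$, so it fails in some $\mathsf M$-frame or $\mathsf P$-frame. Hence there is a map $g$ from $\mathcal F$ to such a frame that preserves atomic statements, and so takes positions to positions. Put $c<_wv$ iff $g(c)\,(S_{g(w)}\cmp R)\,g(v)$. By Lemma~\ref{lem:mp} these relations are conversely well-founded and satisfy the second half of \eqref{eq:cond}.

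For the converse, by Theorem~\ref{thm:modal} it suffices to show that each tight core frame $\langle W,R,S\rangle$ is in $\All^+$. The structures $\langle W,\,S\cmp R,\,S\rangle$ and $\langle W,\,R\cmp S,\,S\rangle$ are simplified frames; the first is an $\mathsf M$-frame and the second a $\mathsf P$-frame. By tightness, an atomic statement holds in the given frame iff it holds in both of them. So a positive implication that holds in both holds in the given frame.
\end{proof}

We close with a remark on the word ``reasonable''. The proof of Theorem~\ref{thm:sound} uses only Lemma~\ref{lem:facts} and the general properties of cuts. These are available in all sequential theories with a poly-time axiom set and a designated interpretation of \sot, which include the reasonable theories of \cite{JV00}. By Theorem~\ref{thm:single}, every class of such theories that contains one of the $T_\infty$ has the same logic \extil{N}. We have not treated the non-sequential theories allowed in \cite{JMV}, for which Pudl\'ak's lemma is not available.

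\end{document}
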